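\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\nH}{\nabla\!_{\mathbb{H}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cyl}{\mathrm{cyl}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Sharp Hardy--Sobolev inequalities in $\bH^n$]{Sharp Hardy--Sobolev inequalities in the Heisenberg group}
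\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp Hardy--Sobolev inequality in the Heisenberg group $\bH^n$ for every $n\ge1$ and every order $0<s<2$, with an explicit constant and an explicit list of all extremals. The weight is comparable to the power $-s$ of the Carnot--Carath\'eodory distance. The two ends of the family are the Sobolev inequality of Jerison and Lee and the Hardy inequality of Garofalo and Lanconelli.

The main step replaces symmetric rearrangement, which is not available in $\bH^n$. We show that the extremals of a subcritical weighted Sobolev inequality are cylindrically symmetric whenever the weight is a subharmonic function of $|\xi|^2+4iz$, under mild conditions at the boundary of the half-plane. This also covers the powers of the Kor\'anyi gauge and of the distance from the center.
\end{abstract}

\maketitle

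\section{Introduction}

For $d\ge3$ and $0\le s\le2$, the Euclidean Hardy--Sobolev inequality reads
\begin{equation}\label{eq:eucl}
\int_{\R^d}|\nabla u|^2\,dx\ge S\left(\int_{\R^d}\frac{|u|^q}{|x|^s}\,dx\right)^{2/q},\qquad q=\frac{2(d-s)}{d-2},\qquad u\in C_c^\infty(\R^d).
\end{equation}
It is the Sobolev inequality for $s=0$ and the Hardy inequality for $s=2$. For $s<2$ the optimal constant is attained by $(1+|x|^{2-s})^{-(d-2)/(2-s)}$, see \cite{GMGT,Lieb}. The proof reduces \eqref{eq:eucl} to radial functions by rearrangement and then solves a one-dimensional problem.

Our aim is to obtain the corresponding result in the Heisenberg group. We write points of $\bH^n$ as $(\xi,z)\in\C^n\times\R$, with $\xi_j=x_j+iy_j$, and denote by $\nH$ the gradient along the orthonormal frame
\[
X_j=\partial_{x_j}-\frac{y_j}2\partial_z,\qquad Y_j=\partial_{y_j}+\frac{x_j}2\partial_z,\qquad j=1,\dots,n.
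\]
The homogeneous dimension is $Q=2n+2$, and $\delta$ is the Carnot--Carath\'eodory distance from the origin. Integrals over $\bH^n$ are taken with respect to $d\xi\,dz$. The function
\[
w=|\xi|^2+4iz
\]
takes values in the closure of the half-plane $\Pi=\{\Re w>0\}$, and $N=|w|^{1/2}$ is the Kor\'anyi gauge. Powers of $w$ are principal values.

Sharp versions of both ends of \eqref{eq:eucl} are known in $\bH^n$. Jerison and Lee \cite{JL88} proved that $|1+w|^{-n}$ is an extremal for the Folland--Stein inequality
\begin{equation}\label{eq:JL}
\int_{\bH^n}|\nH u|^2\ge S\left(\int_{\bH^n}|u|^{2+2/n}\right)^{n/(n+1)},
\end{equation}
and Frank and Lieb \cite{FL} gave a second proof. Garofalo and Lanconelli \cite{GL} proved the sharp Hardy inequality
\begin{equation}\label{eq:GL}
\int_{\bH^n}|\nH u|^2\ge n^2\int_{\bH^n}\frac{|\nH N|^2}{N^2}\,u^2.
\end{equation}
The form of the weight matters. Franceschi and Prandi \cite{FP} showed that the optimal constant drops below $n^2$ if the weight in \eqref{eq:GL} is replaced by $\delta^{-2}$, and that no inequality survives if one then keeps only the derivative along $\nH\delta$. See \cite{DFFP} for further results on such unweighted inequalities.

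For $0<s<2$, Hardy--Sobolev and Stein--Weiss inequalities in $\bH^n$ and the existence of their extremals have been studied, e.g., in \cite{HN,CLT}. To our knowledge, no explicit optimal constant or extremal has been found in this range. The proofs of \eqref{eq:JL} rely on conformal invariance, which the weight destroys.

Our starting point is that the weights in \eqref{eq:JL} and \eqref{eq:GL} are $1$ and $\Re w^{-1}$. We therefore set
\[
W_s=\Re w^{-s/2}=N^{-s}\cos\Big(\frac s2\arg w\Big).
\]
Since $\cos(\pi s/4)N^{-s}\le W_s\le N^{-s}$, this weight is comparable to $\delta^{-s}$ for $s<2$. Let $\dot H^1(\bH^n)$ be the completion of the real-valued functions in $C_c^\infty(\bH^n)$ for the norm $\|\nH u\|_2$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $n\ge1$ and $0<s<2$, and set $q=\frac{2(Q-s)}{Q-2}$ and $\alpha=1-\frac s2$. Then
\begin{equation}\label{eq:main}
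\int_{\bH^n}|\nH u|^2\ge S_{n,s}\left(\int_{\bH^n}W_s\,|u|^q\right)^{2/q},\qquad\forall u\in\dot H^1(\bH^n),
\end{equation}
where
\begin{equation}\label{eq:constant}
S_{n,s}=4n^2\left(\frac{\pi^n}{2^{n+3}\,n\,\alpha^2\,\Gamma(n/\alpha)^2}\int_\R\frac{\big|\Gamma\big(\frac{n+2i\tau}{2\alpha}\big)\big|^4}{\big|\Gamma\big(\frac{n+2i\tau}2\big)\big|^2}\,d\tau\right)^{\frac\alpha{n+\alpha}}.
\end{equation}
Equality holds if and only if $u=c\,|\lambda+w^\alpha|^{-n/\alpha}$ for some $c\in\R$ and $\lambda>0$.
\end{thm}

Letting $s\to0$ and $s\to2$ gives \eqref{eq:JL} and \eqref{eq:GL} with their optimal constants, see Remark~\ref{rem:ends}. For $n=s=1$ the integral in \eqref{eq:constant} equals $1-\pi/4$, so that $S_{1,1}^3=4\pi(4-\pi)$. Theorem~\ref{thm:main} also gives explicit constants for the Carnot--Carath\'eodory distance.

\begin{cor}\label{cor:cc}
Let $S^\delta_{n,s}$ be the optimal constant in \eqref{eq:main} when $W_s$ is replaced by $\delta^{-s}$. Then
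\[
S_{n,s}\le S_{n,s}^\delta\le\pi^{s/q}S_{n,s},\qquad 0<s\le1.
\]
For $1<s<2$ the same holds with the lower bound multiplied by $\cos(\pi s/4)^{2/q}$.
\end{cor}

\subsection{Cylindrical symmetry for subharmonic weights}

A function on $\bH^n$ is \emph{cylindrical} if it is invariant under the action of $U(n)$ on $\xi$, i.e., if it depends only on $w$. For such functions, \eqref{eq:main} is a planar inequality which can be proved by optimal transport. The difficulty lies in the reduction to this case. The usual moving plane arguments in $\bH^n$ take a rotational symmetry as a hypothesis \cite{BP,GV}. For ground states of $-\Delta_{\bH}u+u=u^p$, cylindrical symmetry was recently proved in \cite{LTZZ} for large $n$, and for $n\ge2$ in a range of exponents. We obtain the reduction in all dimensions for the following weights.

\begin{defn}\label{def:adm}
A function $W:\Pi\to(0,+\infty)$ is \emph{admissible} if $W\ge c\Re(1+w)^{-1}$ for some $c>0$, and $W$ is the pointwise limit of a non-decreasing sequence of subharmonic functions which extend continuously to $\overline\Pi\cup\{\infty\}$.
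\end{defn}

For $W\ge0$ and a fixed exponent $q$, let $\Lambda(W)\in[0,+\infty]$ be the smallest constant such that
\begin{equation}\label{eq:Lambda}
\int_{\bH^n}W|u|^q\le\Lambda(W)\left(\int_{\bH^n}|\nH u|^2\right)^{q/2},\qquad\forall u\in\dot H^1(\bH^n).
\end{equation}
We define $\Lambda^\cyl(W)$ in the same way, using only cylindrical functions $u$.

\begin{thm}\label{thm:sym}
Let $n\ge1$ and $2<q<2+2/n$, and let $W=W(w)$ be admissible. Then $\Lambda(W)=\Lambda^\cyl(W)$. If this number is finite, every function giving equality in \eqref{eq:Lambda} is cylindrical.
\end{thm}

\begin{rem}\label{rem:examples}
For $0<s<2$, the weights $W_s$ and $|\xi|^{-a}N^{-b}$, with $a,b\ge0$ and $a+b=s$, are admissible. They are bounded below by a multiple of $|1+w|^{-1}$, and they are the increasing limits as $j\to\infty$ of
\[
\frac{\sin(\pi s/2)}\pi\int_{1/j}^j\Re\frac1{w+t}\,\frac{dt}{t^{s/2}}
\qquad\text{and}\qquad
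\big(\Re w+\tfrac1j\big)^{-a/2}\big|w+\tfrac1j\big|^{-b/2}\big|1+\tfrac wj\big|^{-1}.
\]
The first function is harmonic and the second has subharmonic logarithm. Theorem~\ref{thm:sym} does not apply to $\delta^{-s}$, which is not subharmonic near the center, and we do not determine $S_{n,s}^\delta$ exactly.
\end{rem}

Theorem~\ref{thm:sym} follows from an estimate for all positive solutions of the Euler--Lagrange equation on the CR sphere. Let $\bB\subset\C^{n+1}$ be the unit ball, $\bS=\partial\bB$, and $\cA$ the CR Yamabe operator of $\bS$, normalized by $\cA1=n^2/4$. For $e\in\C^{n+1}$ we write $\partial_e=\sum_je_j\,\partial/\partial\zeta_j$.

\begin{thm}\label{thm:sphere}
Let $1<p<p_*:=1+2/n$, and let $K\in C^\infty(\overline\bB)$ be positive and plurisubharmonic. Every positive $v\in C^\infty(\bS)$ solving $\cA v=Kv^p$ has a positive plurisubharmonic extension $U\in C^\infty(\overline\bB)$ such that
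\begin{equation}\label{eq:estimate}
\int_\bB KU^{p-1}|\partial_eU|^2\le\left(\frac{n+1}{n(p_*-p)}\right)^2\int_\bB\frac{|\partial_eK|^2}K\,U^{p+1},\qquad\forall e\in\C^{n+1}.
\end{equation}
In particular, if $K$ does not depend on some of the complex coordinates, neither does $v$.
\end{thm}

\begin{rem}
The closest earlier work is that of Liao and Zhou \cite{LZ}, who proved that singular solutions of the CR Yamabe equation on $\bH^n\setminus\{0\}$ are cylindrical. They extend a solution to the ball by solving a nonlinear equation there, show that the logarithm of the extension is plurisubharmonic, and decompose the quadratic form of its holomorphic derivatives into two squares and a curvature term. We take from them the extension equation, its commutation relations, and the idea of this decomposition.

Logarithmic plurisubharmonicity is suited to weights with subharmonic logarithm, whereas $\log W_s$ is strictly superharmonic. The new point here is that $U^\beta$ is plurisubharmonic for the exponent $\beta=1-p/p_*$. This is due to an exact cancellation for this value of $\beta$ (Lemma~\ref{lem:null}). The curvature term may now be negative, but the subcriticality of $p$ compensates for it in every dimension.
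\end{rem}

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the facts we need on the Cayley transform and on a family of degenerate elliptic operators in the ball. Theorem~\ref{thm:sphere} is proved in Section~\ref{sec:ext} and Theorem~\ref{thm:sym} in Section~\ref{sec:sym}. In Section~\ref{sec:sharp} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:cc}, using a weighted Euclidean inequality established in the appendix.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $m=n/2$, so that $p_*=(m+1)/m$. We write $E(u)=\int_{\bH^n}|\nH u|^2$.

\subsection{Cylindrical functions and the Cayley transform}

If $u=g(w)$ and $F=F(w)\ge0$, a direct computation gives
\begin{equation}\label{eq:cyl}
|\nH u|^2=4\Re w\,|\nabla g|^2,\qquad\int_{\bH^n}F=k_n\int_\Pi F\,(\Re w)^{n-1},\qquad k_n=\frac{\pi^n}{4(n-1)!}.
\end{equation}
Averaging over $U(n)$ shows that the cylindrical functions in $C_c^\infty(\bH^n)$ are dense among those in $\dot H^1(\bH^n)$.

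We identify $\bH^n$ with the boundary of the Siegel domain $\Omega=\{(\xi,w)\in\C^{n+1}\mid\Re w>|\xi|^2\}$. The Cayley transform is the biholomorphism
\[
\cC:\Omega\to\bB,\qquad\cC(\xi,w)=\Big(\frac{2\xi}{1+w},\frac{1-w}{1+w}\Big).
\]
Let $d\varsigma$ be the multiple of the surface measure of $\bS$ for which $\int_\bS F\,d\varsigma=\int_{\bH^n}|1+w|^{-Q}F\circ\cC$. The map $v\mapsto u=|1+w|^{-n}v\circ\cC$ is an isomorphism from the Folland--Stein space $H^1(\bS)$ onto $\dot H^1(\bH^n)$, see \cite{JL87,FL}. For $2<q<2+2/n$ and $s=Q-nq$ we have
\begin{equation}\label{eq:cayley}
E(u)=16\int_\bS v\,\cA v\,d\varsigma=:E(v),\qquad\int_{\bH^n}|1+w|^{-s}(K\circ\cC)\,|u|^q=\int_\bS K|v|^q\,d\varsigma.
\end{equation}
Cylindrical functions correspond to functions of $\zeta_{n+1}$. We denote by $\Lambda_\bS(K)$ and $\Lambda_\bS^\cyl(K)$ the constants analogous to those in \eqref{eq:Lambda}.

The embedding $H^1(\bS)\subset L^q(\bS)$ is compact. Hence, for smooth $K>0$, the constant $\Lambda_\bS(K)$ is attained by a smooth positive solution of $\cA v=Kv^{q-1}$, by the standard argument of \cite[Sections 5 and 6]{JL87}.

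\subsection{A family of operators in the ball}

Let $\rho=1-|\zeta|^2$, $\cE=\sum_j\zeta_j\partial_j$, and
\[
M_{jk}=\delta_{jk}-\zeta_j\bar\zeta_k,\qquad\cD=\sum_{j,k}M_{jk}\partial_j\bar\partial_k,\qquad\langle\partial F,\partial G\rangle=\sum_{j,k}M_{jk}\,\partial_jF\,\overline{\partial_kG}.
\]
The matrix $M$ is non-negative on $\overline\bB$, and $|\partial F|^2$ always stands for $\langle\partial F,\partial F\rangle$. For $a,b\in\R$ set
\[
\cL_{a,b}=(\cE+a)(\bar\cE+b)-\sum_j\partial_j\bar\partial_j=-\cD+b\,\cE+a\,\bar\cE+ab,\qquad\cL_a=\cL_{a,a}.
\]
For $(c,e)\in\C\times\C^{n+1}$ we also need the operator
\[
\Gamma^a_{c,e}=\big(\partial_e-c(\cE+a)\big)\big(\overline{\partial_e}-\bar c(\bar\cE+a)\big).
\]
For $\omega\in\C^{n+1}$ we write $F_\omega=\sum\omega_j\partial_jF$ and $F_{\omega\bar\omega}=\sum\omega_j\bar\omega_k\partial_j\bar\partial_kF$.

\begin{lem}\label{lem:identities}
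The following hold for $F\in C^\infty(\overline\bB)$.
\begin{enumerate}
\item[i.] $\partial_e\cL_{a,b}=\cL_{a+1,b}\,\partial_e$ and $\cL_{m+1}\Gamma^m_{c,e}=\Gamma^{m+1}_{c,e}\cL_m$.
\item[ii.] $\cL_m(\rho F)=\rho\,\cL_{m+1}F$, and $(\cL_mF)|_\bS=\cA(F|_\bS)$.
\item[iii.] $\cL_{m+1}F=p_*\cL_mF+\frac1m\cD F+(m+1)F$.
\item[iv.] If $F>0$ then, at the point $\zeta$ and with $\omega=e-c\zeta$,
\[
\Gamma^a_{c,e}F=F\big[(\log F)_{\omega\bar\omega}+|(\log F)_\omega-ac|^2\big].
\]
\end{enumerate}
\end{lem}

\begin{proof}
The relation $\partial_e\cE=(\cE+1)\partial_e$ gives the first identity in (i), and also $(\cE+a+1)\cL_{a,b}=\cL_{a+1,b}(\cE+a)$. These two identities and their conjugates give the second one.

The first identity in (ii) follows from $\cE\rho=\rho-1$ and
\[
\cD(\rho F)=\rho\,\cD F-\rho(\cE+\bar\cE)F-(n+\rho)F.
\]
It shows that $(\cL_mF)|_\bS$ depends only on $F|_\bS$. On harmonic polynomials of bidegree $(j,k)$ the operator $\cL_m$ is multiplication by $(j+m)(k+m)$, and these are the eigenvalues of $\cA$, see \cite{FL}. Finally, (iii) is obtained by eliminating $(\cE+\bar\cE)F$ between $\cL_mF$ and $\cL_{m+1}F$, and (iv) by expanding.
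\end{proof}

Although $\cL_{m+1}$ degenerates on $\bS$, it behaves like an operator on a closed manifold.

\begin{lem}\label{lem:lift}
The following hold.
\begin{enumerate}
\item[i.] If a real $F\in C^\infty(\overline\bB)$ has a non-positive minimum at $\zeta_0\in\overline\bB$, then $\cL_{m+1}F(\zeta_0)\le0$.
\item[ii.] $\cL_{m+1}$ is invertible on $C^\infty(\overline\bB)$. Its inverse $G$ extends to a positivity preserving bounded operator on $C(\overline\bB)$ and on $L^1(\rho\,d\zeta)$, and a power of $G$ maps $L^1(\rho\,d\zeta)$ boundedly into $L^\infty$.
\item[iii.] Let $F$ be smooth near a compact set $\mathcal K\subset\overline\bB\times\R$. If $\Xi\in C(\overline\bB)$ has its graph in $\mathcal K$ and $\Xi=G[F(\cdot,\Xi)]$, then $\Xi\in C^\infty(\overline\bB)$. Each $C^k$ norm of $\Xi$ is bounded in terms of $k$, $\mathcal K$, and finitely many derivatives of $F$ near $\mathcal K$.
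\end{enumerate}
\end{lem}

\begin{proof}
Identify functions on $\overline\bB$ with $U(2)$-invariant functions on the sphere $\bS'\subset\C^{n+1}\times\C^2$ through the projection $(\zeta,\zeta'')\mapsto\zeta$. Then $\rho=|\zeta''|^2$, and the surface measure projects to a multiple of $\rho\,d\zeta$. Smooth functions correspond to smooth functions, with the same topology, by Whitney's theorem on even functions \cite{Wh}.

Lemma~\ref{lem:identities}(ii), with $n+2$ in place of $n$, shows that $\cL_{m+1}$ corresponds to the CR Yamabe operator of $\bS'$. This is a negative multiple of the sub-Laplacian plus $(m+1)^2$, which gives (i). Its Green kernel is a positive multiple of $|1-x\cdot\bar y|^{-(n+2)}$, see \cite{FL}. The kernel belongs to $L^r$ in each variable for some $r>1$, so (ii) follows from Young's inequality. Finally, $G$ maps $L^\infty$ into the Folland--Stein H\"older spaces of order less than $2$, and gains two derivatives in that scale \cite{FS}. Iterating gives (iii).
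\end{proof}

\section{Plurisubharmonic extensions of positive solutions}\label{sec:ext}

In this section $p$, $K$ and $v$ are as in Theorem~\ref{thm:sphere}, and
\[
\beta=1-\frac p{p_*}\in(0,1).
\]
For $U>0$ we write $f=\log U$ and
\[
\cH_U(\omega)=f_{\omega\bar\omega}+\beta|f_\omega|^2.
\]
Thus $\cH_U\ge0$ means that $U^\beta$ is plurisubharmonic, and it implies that $U$ is plurisubharmonic. We first construct the extension.

\begin{prop}\label{prop:ext}
There is a positive $U\in C^\infty(\overline\bB)$ such that $U|_\bS=v$, $\cL_mU=KU^p$ and $\cH_U\ge0$.
\end{prop}

We use a continuity method, in the spirit of the convexity arguments of \cite{CF}. Fix a smooth positive extension $\tilde v$ of $v$ to $\overline\bB$. Let $\Psi=K\tilde v^pe^{-C\rho}$, with $C$ so large that $\log\Psi$ is strictly plurisubharmonic on $\overline\bB$. For $\tau\in[0,1]$ we consider positive solutions $U\in C^\infty(\overline\bB)$ of
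\begin{equation}\label{eq:Ptau}
\cL_mU=\Phi_\tau:=\tau KU^p+(1-\tau)\Psi,\qquad U|_\bS=v.
\end{equation}
Write $U=\tilde v+\rho\,\Xi$. By Lemma~\ref{lem:identities}(ii), problem \eqref{eq:Ptau} is equivalent to $\Xi=G[F_\tau(\cdot,\Xi)]$, where
\begin{equation}\label{eq:F}
F_\tau(\zeta,x)=\frac{\tau K\tilde v^p+(1-\tau)\Psi-\cL_m\tilde v}\rho+\tau pKx\int_0^1(\tilde v+\lambda\rho x)^{p-1}d\lambda.
\end{equation}
The numerator vanishes on $\bS$ because $\cA v=Kv^p$. Hence $F_\tau$ is smooth on $\{\tilde v+\rho x>0\}$.

If $\cH_U\ge0$, then $\cD U\ge0$, and Lemma~\ref{lem:identities}(iii) gives
\begin{equation}\label{eq:super}
\cL_{m+1}U\ge p_*\Phi_\tau+(m+1)U.
\end{equation}
We also set $\kappa=m(m+1)\beta/p$, so that $m^2+\kappa=m(m+1)/p$. Completing the square in Lemma~\ref{lem:identities}(iv), we get, with $\omega=e-c\zeta$,
\begin{equation}\label{eq:Theta}
\Theta_{c,e}:=\Gamma^m_{c,e}U+\kappa|c|^2U=U\Big[\cH_U(\omega)+\frac m{p(m+1)}\big|pf_\omega-(m+1)c\big|^2\Big].
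\end{equation}

The next lemma is the key step.

\begin{lem}\label{lem:null}
Let $\tau\in[0,1)$, and let $U$ solve \eqref{eq:Ptau} with $\cH_U\ge0$. Then $\cH_U$ is positive definite at every point of $\overline\bB$.
\end{lem}

\begin{proof}
Suppose that $\cH_U(\omega)=0$ at $\zeta_0$ for some $\omega\ne0$. Define the constants
\[
c=\frac{p\,f_\omega(\zeta_0)}{m+1},\qquad e=\omega+c\zeta_0.
\]
By \eqref{eq:Theta}, $\Theta_{c,e}$ is non-negative on $\overline\bB$ and vanishes at $\zeta_0$. Lemma~\ref{lem:lift}(i) gives $\cL_{m+1}\Theta_{c,e}(\zeta_0)\le0$. On the other hand, by Lemma~\ref{lem:identities}(i) and \eqref{eq:super},
\begin{equation}\label{eq:LTheta}
\cL_{m+1}\Theta_{c,e}\ge\tau\Big[\Gamma^{m+1}_{c,e}(KU^p)+p_*\kappa|c|^2KU^p\Big]+(1-\tau)\Gamma^{m+1}_{c,e}\Psi.
\end{equation}
At $\zeta_0$ the last term is strictly positive, by Lemma~\ref{lem:identities}(iv) and the choice of $\Psi$. At the same point we have $(\log(KU^p))_\omega-(m+1)c=(\log K)_\omega$. Therefore
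\[
\Gamma^{m+1}_{c,e}(KU^p)=KU^p\big[(\log K)_{\omega\bar\omega}+|(\log K)_\omega|^2+pf_{\omega\bar\omega}\big]=K_{\omega\bar\omega}U^p+pf_{\omega\bar\omega}KU^p.
\]
Since $\cH_U(\omega)=0$, we also have
\[
pf_{\omega\bar\omega}=-p\beta|f_\omega|^2=-\frac{\beta(m+1)^2}p|c|^2=-p_*\kappa|c|^2.
\]
So the bracket in \eqref{eq:LTheta} equals $K_{\omega\bar\omega}U^p\ge0$ at $\zeta_0$. Thus $\cL_{m+1}\Theta_{c,e}(\zeta_0)>0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:apriori}
The solutions of \eqref{eq:Ptau} with $\tau\in[0,1]$ and $\cH_U\ge0$ are bounded in $C^k(\overline\bB)$ for every $k$, and have a common positive lower bound.
\end{lem}

\begin{proof}
Since $U$ is plurisubharmonic, $0<U\le\max v$. Hence $\rho|\Xi|\le C$, and $\Xi$ is bounded in $L^1(\rho\,d\zeta)$. By \eqref{eq:F} we have $|F_\tau(\cdot,\Xi)|\le C(1+|\Xi|)$, so that $|\Xi|\le C\,G(1+|\Xi|)$. Iterating this inequality and using Lemma~\ref{lem:lift}(ii), we obtain $|\Xi|\le C$.

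It follows that $U\ge\frac12\min\tilde v$ on $\{\rho\le\rho_0\}$ for a fixed $\rho_0>0$. On $\{\rho\ge\rho_0\}$ the operator $\cL_m$ is uniformly elliptic with positive zeroth order coefficient, and $\cL_mU\ge0$. By the maximum principle, $U\ge\frac12(\min\tilde v)\,U_0$ there, where $U_0>0$ solves $\cL_mU_0=0$ with $U_0=1$ on $\{\rho=\rho_0\}$. This gives the lower bound. The graphs of the functions $\Xi$ thus lie in a fixed compact subset of $\{\tilde v+\rho x>0\}$, and Lemma~\ref{lem:lift}(iii) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
Let $\mathcal T$ be the set of $\tau\in[0,1)$ for which \eqref{eq:Ptau} has a positive solution with $\cH_U$ positive definite on $\overline\bB$. By Lemmas~\ref{lem:null} and~\ref{lem:apriori}, $\mathcal T$ is closed in $[0,1)$.

For $\tau=0$ the problem is linear and has a smooth solution $U$. It is positive, since $\cL_mU=\Psi>0$ excludes a non-positive interior minimum. For $(c,e)\ne0$ we have $\cL_{m+1}\Gamma^m_{c,e}U=\Gamma^{m+1}_{c,e}\Psi>0$. Hence $\Gamma^m_{c,e}U>0$ by Lemma~\ref{lem:lift}(i), and so $\Theta_{c,e}>0$. Choosing $c$ so that the square in \eqref{eq:Theta} vanishes shows that $0\in\mathcal T$.

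Now let $\tau\in\mathcal T$, with solution $U$. The differential of the map $\Xi\mapsto\Xi-G[F_\tau(\cdot,\Xi)]$ on $C(\overline\bB)$ is $h\mapsto h-G(Ph)$, where $P=\tau pKU^{p-1}\ge0$. By \eqref{eq:super},
\[
U\ge G(PU)+(m+1)GU.
\]
Thus $h\mapsto G(Ph)$ is a strict contraction for the norm $\sup|h|/U$, and the differential is invertible. The implicit function theorem gives solutions for nearby parameters, depending continuously on the parameter in $C(\overline\bB)$. By Lemma~\ref{lem:lift}(iii) they are smooth and bounded in $C^3$, so the dependence is continuous in $C^2$. Hence $\mathcal T$ is open.

We conclude that $\mathcal T=[0,1)$. By Lemma~\ref{lem:apriori} we can pass to the limit along a sequence $\tau\to1$.
\end{proof}

We next give the version of the two-square decomposition of \cite{LZ} that we need.

\begin{lem}\label{lem:squares}
For every complex $V\in C^\infty(\overline\bB)$ and every real $\phi\in C^\infty(\overline\bB)$,
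\[
\int_\bB\bar V\cL_{m+1,m}V\ge m(m+1)\int_\bB|V|^2\Big[1-\frac2{n+1}\cD\phi+2\Re\cE\phi-|\partial\phi|^2\Big].
\]
\end{lem}

\begin{proof}
We have $\sum_kM_{jk}\zeta_k=\rho\zeta_j$ and $\sum_k\bar\partial_kM_{jk}=-(n+1)\zeta_j$. Integration by parts therefore produces no boundary term, and
\begin{equation}\label{eq:parts}
\int_\bB\langle\partial F_1,\partial F_2\rangle=\int_\bB\bar F_2\big(-\cD F_1+(n+1)\cE F_1\big).
\end{equation}
Apply this to $F_1=F_2=V$ and to $F_1=F_2=\bar V$. Since $m+(m+1)=n+1$, we get
\[
\int_\bB\bar V\cL_{m+1,m}V=\int_\bB\Big[\frac m{n+1}|\partial V|^2+\frac{m+1}{n+1}|\partial\bar V|^2+m(m+1)|V|^2\Big].
\]
The integrand equals
\begin{multline*}
\frac m{n+1}\big|\partial V-(m+1)V\partial\phi\big|^2+\frac{m+1}{n+1}\big|\partial\bar V-m\bar V\partial\phi\big|^2\\
+m(m+1)\Big[|V|^2+\frac2{n+1}\Re\langle\partial\phi,\partial|V|^2\rangle-|V|^2|\partial\phi|^2\Big].
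\end{multline*}
Drop the two squares and use \eqref{eq:parts} with $F_1=\phi$ and $F_2=|V|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $U$ be given by Proposition~\ref{prop:ext}. Its equation reads
\[
KU^{p-1}=-\cD f-|\partial f|^2+2m\Re\cE f+m^2.
\]
We take $\phi=\mu f/m$ in Lemma~\ref{lem:squares}, with $\mu=1-\beta/(n+1)$, and use the equation to eliminate $\Re\cE f$. The bracket in the lemma becomes
\[
(1-\mu)+\frac\mu{m^2}\Big[KU^{p-1}+\frac{\cD f+\beta|\partial f|^2}{n+1}\Big].
\]
The quantity $\cD f+\beta|\partial f|^2$ is the trace of $\cH_U$ against $M$, so it is non-negative. Therefore
\begin{equation}\label{eq:hardy-ball}
\int_\bB\bar V\cL_{m+1,m}V\ge\mu p_*\int_\bB KU^{p-1}|V|^2.
\end{equation}
Now let $V=\partial_eU$. By Lemma~\ref{lem:identities}(i), $\cL_{m+1,m}V=pKU^{p-1}V+(\partial_eK)U^p$. Since $\mu p_*-p=\frac n{n+1}(p_*-p)$, inequality \eqref{eq:hardy-ball} gives
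\[
\frac{n(p_*-p)}{n+1}\int_\bB KU^{p-1}|V|^2\le\int_\bB|\partial_eK|\,|V|\,U^p.
\]
The Cauchy--Schwarz inequality yields \eqref{eq:estimate}. If $\partial_eK=0$ then $\partial_eU=0$. As $U$ is real, it is then constant on the intersection of $\overline\bB$ with each complex line parallel to $e$.
\end{proof}

\section{Symmetry of extremals on $\bH^n$}\label{sec:sym}

Fix $2<q<2+2/n$, and let $p=q-1$ and $s=Q-nq\in(0,2)$. Our weights are singular, so Theorem~\ref{thm:sphere} does not apply to their extremals directly. We use it instead to show that a non-symmetric perturbation of the weight raises the optimal constant only at second order. This statement survives approximation.

Write $\zeta=(\zeta',\zeta_{n+1})$ and $r=(1-|\zeta_{n+1}|^2)^{1/2}$. The slices $\{\zeta_{n+1}=\text{const}\}$ of $\bB$ are balls $B_r\subset\C^n$. We denote by $\nabla'$ the Euclidean gradient in $\zeta'$.

\begin{prop}\label{prop:second}
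There is $C=C(n,q)$ with the following property. Let $K_0=K_0(\zeta_{n+1})\ge0$ be continuous on the closed unit disc and subharmonic in its interior. Let $H\in C^\infty(\overline\bB)$ be plurisubharmonic, with zero mean on the boundary of each slice, and such that
\begin{equation}\label{eq:H}
|H|+r|\nabla'H|\le K_0.
\end{equation}
Then
\[
\Lambda_\bS(K_0+tH)\le(1+Ct^2)\,\Lambda_\bS^\cyl(K_0),\qquad0\le t\le\tfrac12.
\]
\end{prop}

\begin{proof}
By dilating, mollifying and adding a small constant, $K_0$ is a uniform limit of smooth, positive, subharmonic functions which are larger than $K_0$. Both $\Lambda_\bS$ and $\Lambda_\bS^\cyl$ are continuous under uniform convergence. We may thus assume that $K_0$ is smooth and positive. Theorem~\ref{thm:sphere}, applied to a maximizer for $K_0$, then gives $\Lambda_\bS(K_0)=\Lambda_\bS^\cyl(K_0)$.

The function $K=K_0+tH$ is plurisubharmonic, and $K_0/2\le K\le2K_0$. Let $v$ be a positive maximizer for $\Lambda_\bS(K)$ solving $\cA v=Kv^p$, and let $U$ be its extension. The measure $d\varsigma$ is a constant multiple of $r^{-1}$ times the product of the surface measure of $\partial B_r$ and the area measure in $\zeta_{n+1}$. Since $U^q$ is subharmonic on each slice, $\int_{B_r}U^q\le\frac r{2n}\int_{\partial B_r}U^q$. Hence
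\begin{equation}\label{eq:J}
J:=\int_\bB r^{-2}K_0U^q\le C\int_\bS K_0v^q\,d\varsigma.
\end{equation}
Summing \eqref{eq:estimate} over the first $n$ coordinate vectors and using \eqref{eq:H}, we get
\begin{equation}\label{eq:grad}
\int_\bB K_0U^{p-1}|\nabla'U|^2\le Ct^2J.
\end{equation}

Let $A$ be the mean of $U^q$ over a slice $B_r$. Since $H$ has zero mean on $\partial B_r$, the trace and Poincar\'e inequalities in $W^{1,1}(B_r)$ give
\[
\Big|\int_{\partial B_r}HU^q\Big|\le K_0\int_{\partial B_r}|U^q-A|\le CK_0\int_{B_r}U^p|\nabla'U|.
\]
By scaling, $C$ does not depend on $r$. We divide by $r$, integrate in $\zeta_{n+1}$, and use the Cauchy--Schwarz inequality together with \eqref{eq:grad} and \eqref{eq:J}. This yields
\[
\Big|\int_\bS Hv^q\,d\varsigma\Big|\le C\int_\bB r^{-1}K_0U^p|\nabla'U|\le CtJ\le Ct\int_\bS K_0v^q\,d\varsigma.
\]
Therefore
\[
\Lambda_\bS(K)E(v)^{q/2}=\int_\bS Kv^q\,d\varsigma\le(1+Ct^2)\int_\bS K_0v^q\,d\varsigma\le(1+Ct^2)\Lambda_\bS(K_0)E(v)^{q/2}.\qedhere
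\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
We may assume that $\Lambda^\cyl(W)<\infty$. Let $W^{(j)}\uparrow W$ and $c$ be as in Definition~\ref{def:adm}. Replacing $W^{(j)}$ by its maximum with $c\Re(1+w)^{-1}$, we can assume that $W^{(j)}\ge c\Re(1+w)^{-1}$ for all $j$.

Let $h\in C_c^\infty(\bH^n)$ be real, with zero mean on each $U(n)$-orbit. Extend it from $\partial\Omega$ to a real function $\tilde h\in C_c^\infty(\C^{n+1})$, and define on $\overline\Omega$
\[
H=\tilde h-C_1\frac{\Re w-|\xi|^2}{|1+w|^2}=\tilde h-\frac{C_1}4\,\rho\circ\cC.
\]
The function $H\circ\cC^{-1}$ is smooth on $\overline\bB$, and plurisubharmonic if $C_1$ is large. Moreover, $H=h$ on $\bH^n$. Since $\tilde h$ has compact support, there is $\theta>0$ such that
\begin{equation}\label{eq:H2}
\theta\big(|H|+\sqrt{\Re w}\,|\nabla_\xi H|\big)\le c\,\frac{1+\Re w}{|1+w|^2}\le W^{(j)}\qquad\text{on }\overline\Omega.
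\end{equation}

For $\varepsilon>0$ let $\cC_\varepsilon(\xi,w)=\cC(\sqrt\varepsilon\,\xi,\varepsilon w)$. It differs from $\cC$ by an automorphism of $\bB$. It maps each ball $\{w=\text{const}\}$ onto a slice of $\bB$ by a similarity, so it transforms $\sqrt{\Re w}\,|\nabla_\xi H|$ into $r|\nabla'(H\circ\cC_\varepsilon^{-1})|$. By \eqref{eq:H2}, Proposition~\ref{prop:second} applies to $W^{(j)}\circ\cC_\varepsilon^{-1}$ and $\theta H\circ\cC_\varepsilon^{-1}$.

By \eqref{eq:cayley} and a dilation, $\Lambda(|1+\varepsilon w|^{-s}K\circ\cC_\varepsilon)=\varepsilon^{-s/2}\Lambda_\bS(K)$ for every $K\ge0$, and likewise for the cylindrical constants. Since $|1+\varepsilon w|^{-s}W^{(j)}\le W$, we obtain
\[
\int_{\bH^n}|1+\varepsilon w|^{-s}\big(W^{(j)}+t\theta h\big)|u|^q\le(1+Ct^2)\,\Lambda^\cyl(W)\,E(u)^{q/2}
\]
for all $u\in\dot H^1(\bH^n)$ and $0\le t\le\frac12$. Letting $\varepsilon\to0$ and then $j\to\infty$ gives
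\begin{equation}\label{eq:perturbed}
\int_{\bH^n}W|u|^q+t\theta\int_{\bH^n}h|u|^q\le(1+Ct^2)\,\Lambda^\cyl(W)\,E(u)^{q/2}.
\end{equation}
Taking $t=0$ proves that $\Lambda(W)=\Lambda^\cyl(W)$.

Suppose now that $u$ gives equality in \eqref{eq:Lambda}. Cancel the terms of order zero in \eqref{eq:perturbed}, divide by $t$ and let $t\to0$. We get $\int h|u|^q\le0$, and replacing $h$ by $-h$ gives $\int h|u|^q=0$. This applies to $h=g-g\circ R$ for all $g\in C_c^\infty(\bH^n)$ and $R\in U(n)$, so $|u|$ is cylindrical. Finally, \eqref{eq:Lambda} applied to $u_+$ and $u_-$ gives
\[
\big(E(u_+)+E(u_-)\big)^{q/2}\le E(u_+)^{q/2}+E(u_-)^{q/2}.
\]
Since $q>2$, one of $u_\pm$ vanishes. Thus $u$ has constant sign and is cylindrical.
\end{proof}

\section{Sharp Hardy--Sobolev constants on $\bH^n$}\label{sec:sharp}

Let $\alpha$ and $q$ be as in Theorem~\ref{thm:main}. We set $\nu=n/\alpha$, so that $q=2+2/\nu$, and $u_*=|1+w^\alpha|^{-\nu}$. This function is bounded, smooth away from the origin, and belongs to $\dot H^1(\bH^n)$.

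\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:sym} and Remark~\ref{rem:examples}, it suffices to consider cylindrical functions, both for the inequality and for the equality cases.

The map $\eta=w^\alpha$ sends $\Pi$ conformally onto the sector $\Sigma=\{|\arg\eta|<\alpha\pi/2\}$. Consider on $\Sigma$ the weight
\[
\sigma(\eta)=(\Re w)^n=|\eta|^\nu\cos^n\Big(\frac{\arg\eta}\alpha\Big).
\]
It is homogeneous of degree $\nu>1$, belongs to $C^1(\overline\Sigma)$, and vanishes on $\partial\Sigma$. The function $\chi(\vartheta)=\cos^\alpha(\vartheta/\alpha)$ satisfies
\[
\chi''+\chi=\Big(1-\frac1\alpha\Big)\frac\chi{\cos^2(\vartheta/\alpha)}\le0,
\]
so $\sigma^{1/\nu}=|\eta|\chi(\arg\eta)$ is concave.

Let $\partial_1$ be the derivative with respect to $\Re\eta$, and $\eta'=\alpha w^{-s/2}$. Then
\[
|\eta'|^2\,\partial_1\sigma=n(\Re w)^{n-1}|\eta'|^2\Re\frac1{\eta'}=n\alpha(\Re w)^{n-1}W_s.
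\]
For $u=g(\eta)$, formula \eqref{eq:cyl} and the conformal invariance of the Dirichlet integral give
\begin{equation}\label{eq:planar}
E(u)=4k_n\int_\Sigma\sigma|\nabla g|^2,\qquad\int_{\bH^n}W_s|u|^q=\frac{k_n}{n\alpha}\int_\Sigma\partial_1\sigma\,|g|^q.
\end{equation}
The function $u_*$ corresponds to $g_*=|1+\eta|^{-\nu}$.

If $u\in C_c^\infty(\bH^n)$ is cylindrical, we apply Theorem~\ref{thm:sector} to $(g^2+\varepsilon^2g_*^2)^{1/2}$ and let $\varepsilon\to0$. By density and Fatou's lemma, both inequalities of that theorem then hold for $|g|$ whenever $u\in\dot H^1(\bH^n)$ is cylindrical. In particular, $u_*$ is an extremal. By homogeneity and dilation invariance, so are all the functions listed in the statement.

Conversely, let $u\ne0$ be an extremal. As shown above it has constant sign, so we may assume that $g\ge0$. Then $g\in H^1_{\rm loc}(\Sigma)$ is a weak solution of $-\dv(\sigma\nabla g)=c\,\partial_1\sigma\,g^{q-1}$ for some $c>0$. By elliptic regularity in the plane and the strong maximum principle, $g$ is smooth and positive in $\Sigma$. It also satisfies $\int_\Sigma\sigma g^{2q-2}<\infty$, by the first inequality in Theorem~\ref{thm:sector}. The equality case of that theorem shows that $g$ is a multiple of $|\lambda+\eta|^{-\nu}$.

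It remains to compute the constant. Let $I=\int_{\bH^n}W_su_*^q$. By \eqref{eq:planar} and \eqref{eq:ratio}, we have $E(u_*)=4n\alpha\nu I=4n^2I$. Hence
\begin{equation}\label{eq:SI}
S_{n,s}=4n^2I^{1-2/q}=4n^2I^{\alpha/(n+\alpha)}.
\end{equation}
Write $u_*=|F|$, where $F=(1+w^\alpha)^{-\nu}$ is holomorphic, so that $E(u_*)=4k_n\int_\Pi(\Re w)^n|F'|^2$. For $\gamma=\frac n2+i\tau$, the beta integral gives
\[
\widehat F(\gamma):=\int_0^\infty F(t)\,t^{\gamma-1}dt=\frac{|\Gamma(\gamma/\alpha)|^2}{\alpha\,\Gamma(\nu)}.
\]
The Mellin transform of $wF'(w)$ along the ray $\arg w=\varphi$ is $-\gamma e^{-i\varphi\gamma}\widehat F(\gamma)$. We use Plancherel's formula on each ray, and Cauchy's integral
\[
\int_{-\pi/2}^{\pi/2}e^{2\tau\varphi}\cos^n\varphi\,d\varphi=\frac{\pi\,n!}{2^n|\Gamma(1+\gamma)|^2}.
\]
This gives
\[
\int_\Pi(\Re w)^n|F'|^2=\frac{n!}{2^{n+1}}\int_\R\frac{|\widehat F(\gamma)|^2}{|\Gamma(\gamma)|^2}\,d\tau.
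\]
Thus $I=E(u_*)/(4n^2)$ is the expression in parentheses in \eqref{eq:constant}.
\end{proof}

\begin{rem}\label{rem:ends}
In the variables $x=\alpha\log|w|$ and $\varphi=\arg w$ we have
\[
I=\frac{k_n}\alpha\int_{-\pi/2}^{\pi/2}\int_\R\frac{\cos^{n-1}\varphi\,\cos(s\varphi/2)}{(2\cosh x+2\cos\alpha\varphi)^{\nu+1}}\,dx\,d\varphi.
\]
As $s\to0$, dominated convergence and \eqref{eq:SI} show that $S_{n,s}$ tends to the Sobolev quotient of $|1+w|^{-n}$. As $s\to2$, Laplace's method gives $I^{1/(\nu+1)}\to1/4$, so that $S_{n,s}\to n^2$. Passing to the limit in \eqref{eq:main} for $u\in C_c^\infty(\bH^n)$, we recover the optimal constant in \eqref{eq:JL} and the inequality \eqref{eq:GL}. Neither was used in the proof.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
Let $\varphi=\arg w$. The function $1/W_1=N/\cos(\varphi/2)$ is smooth away from the origin and tends to $0$ at the origin. By \eqref{eq:cyl},
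\[
|\nH(1/W_1)|^2=\frac{\cos\varphi}{\cos^4(\varphi/2)}=1-\tan^4(\varphi/2)\le1.
\]
Hence $1/W_1\le\delta$, and in particular $N\le\delta$. For $s\le1$, the concavity of $\log\cos$ gives $W_s\ge W_1^s\ge\delta^{-s}$. For $s>1$ we have $W_s\ge\cos(\pi s/4)\,\delta^{-s}$. This proves the lower bounds. The upper bound follows from $W_s\le N^{-s}$ and the estimate $\delta\le\sqrt\pi\,N$, see \cite[Section~3]{FP}.
\end{proof}

\appendix
\section{A Euclidean weighted inequality on sectors}

The following result is a weighted version of the sharp Sobolev trace inequality. We adapt Nazaret's transport proof of that inequality \cite{Naz}, which builds on \cite{CNV}. The concavity condition on the weight is the one used in \cite{CRS}.

Let $\Sigma=\{|\arg\eta|<\vartheta_0\}\subset\C$, with $0<\vartheta_0<\pi/2$. Let $\sigma\in C^1(\overline\Sigma)$ be smooth and positive in $\Sigma$, zero on $\partial\Sigma$, and homogeneous of degree $\nu>1$. Assume that $\sigma^{1/\nu}$ is concave. Since a concave $1$-homogeneous function lies below its linear tangents,
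\begin{equation}\label{eq:concave}
\frac{\nabla\sigma(\eta)\cdot y}{\sigma(\eta)}\ge\nu\Big(\frac{\sigma(y)}{\sigma(\eta)}\Big)^{1/\nu}\ge0,\qquad\eta\in\Sigma,\quad y\in\overline\Sigma.
\end{equation}
In particular, $\partial_1\sigma\ge0$. We set $D=\nu+2$, $q=2+2/\nu$, $\ell=2q-2=2D/\nu$, $g_*=|1+\eta|^{-\nu}$, and
\[
\mathsf E(g)=\int_\Sigma\sigma|\nabla g|^2,\qquad\mathsf M(g)=\int_\Sigma\partial_1\sigma\,g^q.
\]

\begin{thm}\label{thm:sector}
Let $g\in C^\infty(\Sigma)$ be positive, with $\mathsf E(g)<\infty$ and $\int_\Sigma\sigma g^\ell<\infty$. Then, with $C$ independent of $g$,
\[
\Big(\int_\Sigma\sigma g^\ell\Big)^{2/\ell}\le C\,\mathsf E(g),\qquad\frac{\mathsf M(g)}{\mathsf M(g_*)}\le\Big(\frac{\mathsf E(g)}{\mathsf E(g_*)}\Big)^{q/2}.
\]
Equality in the second inequality implies that $g=c\,|\lambda+\eta|^{-\nu}$ for some $c,\lambda>0$.
\end{thm}

\begin{proof}
Let $A=\int_\Sigma\sigma g_*^q=\int_\Sigma\sigma g_*^\ell|1+\eta|^2<\infty$. We identify $1\in\C$ with the first coordinate vector. Since $\nabla g_*=-\nu g_*^{q-1}(1+\eta)$, we have $\mathsf E(g_*)=\nu^2A$. Integrating $g_*^q\dv(\sigma(1+\eta))$ by parts gives $DA+\mathsf M(g_*)=q\nu A$. Therefore
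\begin{equation}\label{eq:ratio}
\mathsf M(g_*)=\nu A,\qquad\mathsf E(g_*)=\nu\,\mathsf M(g_*).
\end{equation}

By homogeneity we may assume that $\int\sigma g^\ell=\int\sigma g_*^\ell$. By \cite{Mc95,Mc97}, there is a convex function $\psi$ on $\Sigma$ whose gradient $T$ transports $\sigma g^\ell$ onto $\sigma g_*^\ell$. Moreover,
\[
\sigma g^\ell=\sigma(T)\,g_*(T)^\ell\det\nabla T\qquad\text{a.e.},
\]
where $\nabla T$ is the pointwise Hessian of $\psi$. Below, divergences are also pointwise. Since $\ell-q=\ell/D$, the arithmetic-geometric mean inequality and \eqref{eq:concave} give
\begin{equation}\label{eq:amgm}
A=\int_\Sigma\sigma g^q\Big(\frac{\sigma(T)}\sigma\det\nabla T\Big)^{1/D}\le\frac1D\int_\Sigma g^q\dv(\sigma T).
\end{equation}

Let $Y=T+1$. It takes values in $\overline\Sigma$ and satisfies $\int\sigma g^\ell|Y|^2=A$. We claim that
\begin{equation}\label{eq:ibp}
\int_\Sigma g^q\dv(\sigma Y)\le-q\int_\Sigma\sigma g^{q-1}\nabla g\cdot Y.
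\end{equation}
Since $\psi$ is convex, the pointwise divergence of $\sigma Y$ is non-negative and is bounded above by the distributional one. We test the latter against $g^q\chi_1\chi_2$. Here $\chi_1=\min\{1,(k\sigma-1)_+\}$, and $\chi_2$ is a cut-off which equals $1$ for $|\eta|\le R$, vanishes for $|\eta|\ge2R$, and satisfies $|\nabla\chi_2|\le C/R$. The term containing $\nabla\chi_1$ is non-positive by \eqref{eq:concave}. The term containing $\nabla\chi_2$ is at most
\[
C\Big(\int_{|\eta|>R}\sigma g^\ell|Y|^2\Big)^{1/2}\Big(R^{-2}\int_{|\eta|<2R}\sigma g^2\Big)^{1/2}.
\]
The first factor tends to $0$ as $R\to\infty$. The second is bounded by H\"older's inequality, because $1-2/\ell=2/D$. Letting $k,R\to\infty$ proves \eqref{eq:ibp}.

Combining \eqref{eq:amgm}, \eqref{eq:ibp} and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:chain}
DA+\mathsf M(g)\le q\sqrt{A\,\mathsf E(g)}.
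\end{equation}
As $\mathsf M(g)\ge0$, this proves the first inequality. Let $x=(\mathsf E(g)/\mathsf E(g_*))^{1/2}$. Dividing \eqref{eq:chain} by $\nu A$ and using $D/\nu=q-1$ gives
\[
\frac{\mathsf M(g)}{\mathsf M(g_*)}\le qx-(q-1)\le x^q,
\]
which is the second inequality.

If equality holds, then it holds at each step. Equality in the Cauchy--Schwarz inequality shows that $Y$ is a constant multiple of $g^{1-q}\nabla g$, so $\psi$ is smooth. Equality in \eqref{eq:amgm} shows that its Hessian is a multiple of the identity at each point. Hence $T(\eta)=a\eta+\eta_0$ for constants $a>0$ and $\eta_0\in\C$. Since $T(\overline\Sigma)=\overline\Sigma$ and $\overline\Sigma$ contains no line, $\eta_0=0$. The Monge--Amp\`ere equation now shows that $g$ is a multiple of $g_*(a\eta)$.
\end{proof}

\end{document}
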